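\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm, mathrsfs, enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Bcal}{{\mathcal B}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Ncal}{{\mathcal N}}
\newcommand{\Vcal}{{\mathcal V}}
\newcommand{\Xcal}{{\mathcal X}}
\newcommand{\Ycal}{{\mathcal Y}}
\newcommand{\Zcal}{{\mathcal Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Rex}{\mathrm{Rex}}
\newcommand{\PrL}{\mathrm{Pr}^{L}}
\newcommand{\modd}{\text{\normalfont -mod}}
\newcommand{\shom}{\mathscr{H}\!\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Funct}{Funct}
\DeclareMathOperator{\Ind}{Ind}
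\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sect}{Sect}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\RMod}{RMod}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\laxcolim}{laxcolim}

\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{warning}[subsubsection]{Warning}

\title{Dualizable presentable $(\infty,n)$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $n \geq 2$ a presentable $(\infty,n)$-category is dualizable if and only if it is the category of modules over a monoidal presentable $(\infty,n-1)$-category. Thus the dualizable categories without compact generators, which are abundant for $n = 1$, have no higher counterpart. The result holds over an arbitrary base. It implies that topological field theories with values in presentable $(\infty,n)$-categories factor through a Morita category, and that every invertible presentable $(\infty,n)$-category comes from an Azumaya algebra. We deduce it from a $2$-categorical form of the telescope conjecture, which we prove.
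\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Dualizability is the finiteness condition on a presentable $(\infty,1)$-category under which one can take traces, describe functors by kernels, or begin to build a topological field theory. The first examples are the categories of modules over a ring. There are many others. Sheaves on locally compact Hausdorff spaces, almost modules and nuclear modules form dualizable categories which are usually not compactly generated, and an extensive theory has been developed in order to handle them \cite{Efimov, KNP, Ramzi}.

Presentable $(\infty,n)$-categories were introduced by Stefanich \cite{Stefanich} as a setting for algebra with higher categories, and as a target for higher sheaf theories. They are now the foundation of the geometry of Scholze and Stefanich \cite{Scholze}. In some respects they behave worse as $n$ grows: Aoki \cite{Aoki} has shown that presentable $(\infty,2)$-categories do not admit all small limits. One might therefore expect the dualizable objects to become more and more exotic.

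This paper shows that the opposite happens. We determine the dualizable presentable $(\infty,n)$-categories for every $n \geq 2$, over every base, and find that all of them are categories of modules.

We now describe the results. From here on ``$n$-category'' means $(\infty,n)$-category, and ``category'' means $(\infty,1)$-category.

\subsection{The recognition theorem}
Let $\Ecal$ be a cocomplete symmetric monoidal category, whose tensor product preserves colimits in each variable. In \cite{Stefanich} one attaches to $\Ecal$ another such category $\Ecal\modd_\pr$, whose objects are the presentable $\Ecal$-modules. Repeating this $n$ times gives the category $\Ecal\modd^n_\pr$ of presentable $\Ecal$-linear $n$-categories. When $\Ecal$ is the category of spaces this is $n\PrL$. Taking for $\Ecal$ spectra, modules over a commutative ring spectrum, or ordinary vector spaces gives the stable and linear variants.

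An algebra $\Acal$ in $\Ecal\modd^{n-1}_\pr$ has a category of right modules, which is a dualizable object of $\Ecal\modd^n_\pr$. Our main result is the converse.

\begin{theorem}\label{thm main}
Let $n \geq 2$ and let $\Ccal$ be an object of $\Ecal\modd^n_\pr$. The following are equivalent:
\begin{enumerate}[\normalfont (i)]
\item The object $\Ccal$ is dualizable.
\item There is an algebra $\Acal$ in $\Ecal\modd^{n-1}_\pr$ such that $\Ccal \simeq \RMod_\Acal(\Ecal\modd^{n-1}_\pr)$.
\item The object $\Ccal$ is a retract of an object as in {\normalfont (ii)}.
\end{enumerate}
\end{theorem}

For instance, the dualizable objects of $2\PrL$ are exactly the $2$-categories of module categories over presentable monoidal categories.

\begin{remark}
The hypothesis $n \geq 2$ cannot be removed. The derived category of sheaves of abelian groups on the real line is dualizable \cite{Efimov}, and has no nonzero compact object \cite{Neeman}.

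The theorem also holds, with the same proof, for the $\kappa$-compactly generated $n$-categories of \cite{Aoki}, for each uncountable regular cardinal $\kappa$. This includes the case $\kappa = \aleph_1$.
\end{remark}

Functors between module categories are given by bimodules, so the objects in (ii) span the Morita category of algebras in $\Ecal\modd^{n-1}_\pr$. Morita categories are the usual source of extended field theories, and much is known about which of their objects are fully dualizable or invertible; see \cite{DSS, BJS} and the recent papers \cite{BV, SSS}. Theorem \ref{thm main} says that passing from algebras to all presentable $n$-categories produces no new theories.

\begin{corollary}\label{cor morita}
Let $n \geq 2$. The full subcategory of $\Ecal\modd^n_\pr$ on the dualizable objects is the Morita category of algebras in $\Ecal\modd^{n-1}_\pr$. In particular, this Morita category is idempotent complete, and every symmetric monoidal functor from a bordism category to $\Ecal\modd^n_\pr$ factors through it.
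\end{corollary}

Recall that an algebra is Azumaya if its tensor product with some other algebra is Morita equivalent to the unit.

\begin{corollary}\label{cor brauer}
Let $n \geq 2$. Passage to right modules is an isomorphism from the group of Morita equivalence classes of Azumaya algebras in $\Ecal\modd^{n-1}_\pr$ to the Picard group of $\Ecal\modd^n_\pr$.
\end{corollary}

For $n = 1$ the corresponding question goes back to To\"en \cite{Toen}, and is discussed in the introduction of \cite{Ramzi}. It is not formal there: the positive answer of \cite{Classification} concerns truncated connective ring spectra, and rests on commutative algebra. Similarly, the existence of a compact generator is known to be local for the \'etale topology, by theorems of To\"en and Antieau--Gepner \cite{Toen, AG}. For $n \geq 2$ no condition on the cover is needed beyond descent itself.

\begin{corollary}\label{cor descent}
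Let $n \geq 2$ and let $\Ecal \rightarrow \Ecal_\alpha$ be a cone of cocomplete symmetric monoidal categories such that $\Ecal\modd^n_\pr \rightarrow \lim_\alpha \Ecal_\alpha\modd^n_\pr$ is an equivalence. An object of $\Ecal\modd^n_\pr$ is a category of modules over an algebra if and only if its base change to every $\Ecal_\alpha$ is.
\end{corollary}

\subsection{The telescope property}
Fix an uncountable regular cardinal $\kappa$, and let $\Rex$ be the category of small categories with $\kappa$-small colimits. A presentable module $\Ycal$ over $\Rex$ has Hom objects $\shom_\Ycal(y,t)$ in $\Rex$, so we may think of it as a $2$-category. We call $y$ atomic if $\shom_\Ycal(y,-)$ preserves colimits. This is the $2$-categorical analogue of a compact object of a stable category.

The telescope conjecture for a compactly generated stable category asserts that a subcategory whose inclusion has a colimit preserving right adjoint is generated by compact objects. It fails for derived categories of rings \cite{Keller} and for spectra \cite{BHLS}. Its failure is the source of all dualizable stable categories that are not compactly generated. One categorical level higher it is always true.

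\begin{theorem}\label{thm telescope}
Let $\Ycal$ be a presentable $\Rex$-module which is generated under colimits by atomic objects. Let $\Xcal \rightarrow \Ycal$ be a fully faithful morphism of presentable $\Rex$-modules whose right adjoint preserves colimits. Then $\Xcal$ is generated under colimits by objects which are atomic in $\Ycal$.
\end{theorem}

Ramzi \cite{Ramzi} has shown that every dualizable module admits an embedding of this kind. Through this result, theorem \ref{thm main} reduces to theorem \ref{thm telescope}.

\subsection{The role of lax colimits}
Let $b \rightarrow x$ be a map from an atomic object of $\Ycal$ to an object of $\Xcal$. We show that it can be subdivided indefinitely. The result is a diagram indexed by a linear order, in which atomic objects and objects of $\Xcal$ alternate along the dyadic rationals. Subdivisions of this sort are familiar from the interpolation property of continuous categories \cite{JJ}, and from the version of Urysohn's lemma for dualizable categories \cite{Efimov, KNP}. We have borrowed the idea from there. In a stable $1$-category the colimit of such a diagram lies in $\Xcal$, but there is no reason for it to be compact.

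In a $2$-category one can take the lax colimit instead. Lax colimits are absolute when the Hom categories have enough colimits, so they preserve atomic objects. This principle is also known; see \cite{CKW, CDW}. The new point is that the lax colimit of the atomic terms and the lax colimit of the terms in $\Xcal$ have a common retract, cut out by a continuity condition. This retract is atomic, lies in $\Xcal$, and receives the original map from $b$. The other ingredient is that atomic objects are projective with respect to localizations. This provides the subdivisions, and shows that the retracts we construct generate $\Xcal$.

\subsection{Organization}
Section 2 studies atomic objects, and their behavior with respect to lax colimits and localizations. Section 3 constructs the common retract described above and proves theorem \ref{thm telescope}. In section 4 we prove theorem \ref{thm main} and its corollaries, work out an example, and state a question about $\mathbb{E}_k$-algebras which we leave open.

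\subsection{Conventions and notation}\label{subsection conventions}
Our references for higher category theory are \cite{HTT} and \cite{HA}. We write $\Hom$ for mapping spaces, $\Funct$ for functor categories, and $\Ccal^{\leq 0}$ for the space of objects of $\Ccal$. A category is generated under colimits by a class of objects if it is the smallest full subcategory which contains them and is closed under small colimits.

Sections 2--4 take place in a fixed universe, to which the words ``small'' and ``presentable'' refer. In this universe we fix an uncountable regular cardinal $\kappa$. Then countable colimits are $\kappa$-small, and categories with $\kappa$-small colimits are idempotent complete. We write $\Ycal^\kappa$ for the full subcategory of $\kappa$-compact objects of $\Ycal$.

Let $\Rex$ be the category of small categories with $\kappa$-small colimits and functors preserving them, with the tensor product of \cite{HA} section 4.8.1. For a commutative algebra $\Ecal$ in $\Rex$ we write $\Ecal\modd$ for the category of $\Ecal$-modules in $\Rex$, and we put $\Ecal\modd_\pr = (\Ecal\modd)^\kappa$. This is again a commutative algebra in $\Rex$. We set $\Ecal\modd^0_\pr = \Ecal$ and $\Ecal\modd^{n}_\pr = (\Ecal\modd^{n-1}_\pr)\modd_\pr$.

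If our universe is that of large sets and $\kappa$ is the smallest large cardinal, these are the categories of \cite{Stefanich} section 5.2. For small $\kappa$ they are the categories of $\kappa$-compact objects in the towers of \cite{Aoki}. The proofs below cover both cases.

\section{Atomic objects}

In a stable category with compact generators, one controls arbitrary objects by two facts: compact objects are closed under finite colimits, and every object is a filtered colimit of them. Atomic objects of a $\Rex$-module are not closed under finite colimits. The purpose of this section is to find substitutes.

In \ref{subsection modules} we collect the properties of $\Rex$ that we need and define atomic objects. In \ref{subsection lax} we show that they are closed under lax colimits. In \ref{subsection localizations} we show that maps out of them lift along localizations, and that if they generate, then every $\kappa$-compact object is a localization of one of them.

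\subsection{Modules over $\Rex$}\label{subsection modules}

\begin{remark}\label{remark rex}
We use the following standard facts; see \cite{HTT} section 5.5.7, \cite{HA} section 4.8.1 and \cite{Aoki} section 2.1.
\begin{enumerate}[\normalfont (i)]
\item The functor $\Ind_\kappa$ is a symmetric monoidal equivalence from $\Rex$ to the category $\PrL_\kappa$ of $\kappa$-compactly generated presentable categories and left adjoints preserving $\kappa$-compact objects. The inclusion $\PrL_\kappa \rightarrow \PrL$ is symmetric monoidal and preserves colimits. The category $\Rex$ is itself a commutative algebra in $\PrL_\kappa$.
\item The forgetful functor $\Rex \rightarrow \Cat$ is conservative, and preserves limits and $\kappa$-filtered colimits. Its left adjoint $\Fr$ is symmetric monoidal. It follows that $\Rex$ is generated under colimits by $\Fr([1])$. This object is dualizable, with dual $\Fr([1]^\op)$.
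\item In $\Rex$, products indexed by $\kappa$-small sets agree with coproducts.
\end{enumerate}
\end{remark}

\begin{notation}
By a $\Rex$-module we shall mean a module over $\Rex$ in $\PrL$. Let $\Ycal$ be a $\Rex$-module. For objects $y, t$ of $\Ycal$ we let $\shom_\Ycal(y,t)$ be the object of $\Rex$ representing $v \mapsto \Hom_\Ycal(v \otimes y, t)$. Its space of objects is $\Hom_\Ycal(y,t)$, and we call its arrows $2$-morphisms. The functor $\shom_\Ycal(-,t)$ takes colimits to limits.

For a small category $C$ we write $C \cdot y = \Fr(C) \otimes y$, so that
\[
\shom_\Ycal(C \cdot y, t) = \Funct(C, \shom_\Ycal(y,t)).
\]
In particular, a $2$-morphism between maps $y \rightarrow t$ is the same as a map $[1] \cdot y \rightarrow t$.
\end{notation}

The next lemma is a form of \cite{Stefanich} proposition 5.5.3.

\begin{lemma}\label{lemma linear}
Let $\Vcal$ be a presentable symmetric monoidal category generated under colimits by dualizable objects. Let $f$ be a morphism of $\Vcal$-modules in $\PrL$ whose right adjoint $f^R$ preserves colimits. Then $f^R$ is $\Vcal$-linear: the canonical maps $v \otimes f^R(t) \rightarrow f^R(v \otimes t)$ are isomorphisms.
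\end{lemma}
\begin{proof}
Both sides preserve colimits in $v$, so we may take $v$ dualizable. The map is then obtained by passing to right adjoints in the isomorphism $f(v^\vee \otimes -) \simeq v^\vee \otimes f(-)$.
\end{proof}

\begin{definition}
An object $b$ of a $\Rex$-module $\Ycal$ is atomic if $\shom_\Ycal(b,-) : \Ycal \rightarrow \Rex$ preserves small colimits.
\end{definition}

\begin{remark}\label{remark atomic}
If $b$ is atomic then $\shom_\Ycal(b,-)$ is a morphism of $\Rex$-modules, by lemma \ref{lemma linear}. So our terminology agrees with that of \cite{BMS, Ramzi}. Retracts of atomic objects are atomic. Atomic objects are $\kappa$-compact, since $(-)^{\leq 0}: \Rex \rightarrow \Spc$ preserves $\kappa$-filtered colimits. In particular they form an essentially small class. If they generate $\Ycal$ under colimits, then $\Ycal$ is $\kappa$-compactly generated, and $\Ycal^\kappa$ is their closure under $\kappa$-small colimits.
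\end{remark}

\subsection{Lax colimits}\label{subsection lax}
In this subsection an indexing category is an ordinary category with fewer than $\kappa$ morphisms.

\begin{notation}\label{notation sections}
Let $K$ be an indexing category and let $G: K \rightarrow \Rex$ be a functor. We write $\Sect(G)$ for the category of sections of the cocartesian fibration classified by $G$. A section consists of objects $c_k$ in $G(k)$ and coherent maps $G(\alpha)(c_{k'}) \rightarrow c_{k}$ for the arrows $\alpha: k' \rightarrow k$. The category $\Sect(G)$ has $\kappa$-small colimits, computed objectwise.

For a functor of indexing categories $u: K' \rightarrow K$, the restriction functor $u^*: \Sect(G) \rightarrow \Sect(Gu)$ has a left adjoint $u_!$, given by relative left Kan extension (\cite{HTT} section 4.3):
\begin{equation}\label{eq kan}
(u_! c)_k = \colim_{(k',\ \alpha: u(k') \rightarrow k)} G(\alpha)(c_{k'}).
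\end{equation}
These colimits are $\kappa$-small. Hence $u_!$ commutes with the functors induced by maps $G \rightarrow G'$ in $\Funct(K, \Rex)$.
\end{notation}

\begin{proposition}\label{prop sections}
For every indexing category $K$, the functor $\Sect: \Funct(K,\Rex) \rightarrow \Rex$ preserves small colimits.
\end{proposition}
\begin{proof}
Put $\Pi(G) = \prod_{k} G(k)$. The functor $\Pi$ preserves colimits by remark \ref{remark rex} (iii). Applying notation \ref{notation sections} to the inclusion of the set of objects of $K$, we obtain an adjunction
\[
L : \Pi(G) \rightleftarrows \Sect(G) : U
\]
in the $2$-category $\Rex$. The functor $U$ is conservative and preserves geometric realizations. It is therefore monadic, and every section is a geometric realization of objects in the image of $L$.

Let $G = \colim_a G_a$, and put $S = \colim_a \Sect(G_a)$. The adjunctions for the $G_a$ commute with the transition functors, so they form an adjunction in the $2$-category of diagrams indexed by $a$ (\cite{Haugseng} theorem 4.6). Passage to the colimit is a $2$-functor, since the action of $\Cat$ on $\Rex$ preserves colimits. We thus get an adjunction
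\[
L' : \Pi(G) \rightleftarrows S : U'
\]
in $\Rex$, together with a map of adjunctions to $L \dashv U$. In other words, the comparison functor $\theta: S \rightarrow \Sect(G)$ satisfies $\theta L' \simeq L$ and $U \theta \simeq U'$, and it induces an isomorphism of monads $U'L' \simeq UL$.

The category $S$ is the closure under $\kappa$-small colimits of the images of the $\Sect(G_a)$, hence also of the image of $L'$. So $U'$ is conservative. It preserves geometric realizations, being a morphism in $\Rex$, and is therefore monadic. It follows from \cite{HA} corollary 4.7.3.16 that $\theta$ is an equivalence.
\end{proof}

\begin{construction}\label{construction lax}
Let $\Ycal$ be a $\Rex$-module, $I$ an indexing category, and $F: I \rightarrow \Ycal$ a diagram. Its lax colimit is the coend
\[
\laxcolim F = \int^{i \in I} (I_{i/})^\op \cdot F(i).
\]
By the end formula for categories of sections (\cite{GHN} proposition 7.1) there is an equivalence
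\begin{equation}\label{eq lax}
\shom_\Ycal(\laxcolim F, t) \simeq \Sect\big(\shom_\Ycal(F(-),t)\big)
\end{equation}
which is natural in $t$. Here $\shom_\Ycal(F(-),t)$ is a functor on $I^\op$. A full subcategory of $\Ycal$ which is closed under colimits and the action of $\Rex$ is closed under lax colimits.
\end{construction}

\begin{corollary}\label{cor lax atomic}
Lax colimits of atomic objects over indexing categories are atomic. In particular, $\kappa$-small coproducts of atomic objects are atomic, and $[1] \cdot b$ is atomic whenever $b$ is.
\end{corollary}
\begin{proof}
Combine \eqref{eq lax} with proposition \ref{prop sections}. The two special cases are those of a discrete diagram and of a constant diagram on $[1]$.
\end{proof}

\subsection{Localizations}\label{subsection localizations}

\begin{definition}
Let $w$ be an object of a $\Rex$-module $\Ycal$, and let $\Sigma$ be a small family of $2$-morphisms $\sigma_j: [1] \cdot y_j \rightarrow w$. We define $w[\Sigma^{-1}]$ as the pushout of
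\[
w \longleftarrow \bigsqcup_j \ [1] \cdot y_j \longrightarrow \bigsqcup_j \ y_j.
\]
A localization is a map of the form $w \rightarrow w[\Sigma^{-1}]$. We call the $y_j$ the domains of $\Sigma$.
\end{definition}

\begin{remark}\label{remark localization}
The category $\shom_\Ycal(w[\Sigma^{-1}],t)$ is the full subcategory of $\shom_\Ycal(w,t)$ on the maps $f$ such that each $f \sigma_j$ is an invertible arrow of $\shom_\Ycal(y_j,t)$. It is clear from the definition that morphisms of $\Rex$-modules preserve localizations.
\end{remark}

\begin{lemma}\label{lemma lifting}
Let $q: w \rightarrow w'$ be a localization in a $\Rex$-module $\Ycal$, and let $b$ be atomic. Then every map $b \rightarrow w'$ lifts to $w$.
\end{lemma}
\begin{proof}
Since $\shom_\Ycal(b,-)$ is a morphism of $\Rex$-modules, it suffices to show that a localization $q: C \rightarrow C'$ in $\Rex$ is essentially surjective. By remark \ref{remark rex} (i), the functor $\Ind_\kappa(q)$ is the universal colimit preserving functor inverting a small set of arrows. It is thus a Bousfield localization, and in particular it is essentially surjective.

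Let $d$ be an object of $C'$. By the above we may write $d = \colim_{a} q(c_a)$ in $\Ind_\kappa(C')$, for a diagram in $C$ indexed by a $\kappa$-filtered poset. As $d$ is $\kappa$-compact, some $q(c_{a_0}) \rightarrow d$ has a section $s$. Given $a_m \geq a_0$, compactness of $q(c_{a_m})$ provides $a_{m+1} \geq a_m$ such that the transition map $q(c_{a_m}) \rightarrow q(c_{a_{m+1}})$ is homotopic to the composite
\[
q(c_{a_m}) \longrightarrow d \xrightarrow{\ s\ } q(c_{a_0}) \longrightarrow q(c_{a_{m+1}}).
\]
The sequence $q(c_{a_m})$ is then interleaved with the constant sequence $d$. Hence $d \simeq q(\colim_m c_{a_m})$, and this countable colimit exists in $C$.
\end{proof}

\begin{proposition}\label{prop presentation}
Let $\Ycal$ be a $\Rex$-module generated under colimits by atomic objects. For every $\kappa$-compact object $w$ there is a localization $b \rightarrow w$ with $b$ atomic.
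\end{proposition}
\begin{proof}
The class of objects which are localizations of an atomic object contains the atomic objects. It is closed under $\kappa$-small coproducts by corollary \ref{cor lax atomic}. By remark \ref{remark atomic}, it remains to show that it is closed under coequalizers.

Let $\alpha, \beta: w_0 \rightarrow w_1$ be maps, and let $q_i : b_i \rightarrow w_i = b_i[\Sigma_i^{-1}]$ be localizations with $b_0$ and $b_1$ atomic. By lemma \ref{lemma lifting}, the maps $\alpha q_0$ and $\beta q_0$ lift to maps $\alpha', \beta' : b_0 \rightarrow b_1$. Let $b$ be the lax colimit of this parallel pair. It is atomic by corollary \ref{cor lax atomic}. A map $b \rightarrow t$ consists of maps $g_0: b_0 \rightarrow t$ and $g_1: b_1 \rightarrow t$, together with $2$-morphisms
\[
g_1 \alpha' \longrightarrow g_0 \longleftarrow g_1 \beta'.
\]
Let $\Sigma$ consist of the two universal such $2$-morphisms and the image of $\Sigma_1$ under $b_1 \rightarrow b$. A map $b[\Sigma^{-1}] \rightarrow t$ then amounts to a map $g: w_1 \rightarrow t$ with an isomorphism $g \alpha q_0 \simeq g \beta q_0$. Restriction along $q_0$ is fully faithful, so the latter is the same as an isomorphism $g\alpha \simeq g\beta$. Hence $b[\Sigma^{-1}]$ is the coequalizer of $\alpha$ and $\beta$.
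\end{proof}

\begin{lemma}\label{lemma detect}
Let $\Ycal$ be a $\Rex$-module generated under colimits by atomic objects. An arrow of $\shom_\Ycal(y,t)$ is invertible if and only if its restriction along every map $b \rightarrow y$ with $b$ atomic is invertible.
\end{lemma}
\begin{proof}
The class of $y$ for which this holds contains the atomic objects. It is closed under colimits, because an arrow in a limit of categories is invertible as soon as all its components are.
\end{proof}

\section{The telescope property}

This section contains the proof of theorem \ref{thm telescope}. We must produce objects which belong to two classes at once: the atomic objects, and the objects of $\Xcal$. Both classes are closed under countable lax colimits and retracts. We exploit this by placing them alternately along a dense linear order.

In \ref{subsection continuous} we show that the lax colimits of the two halves of such a diagram have a common retract. In \ref{subsection interpolation} we construct the diagrams, and conclude that every map from an atomic object into $\Xcal$ factors through an atomic object of $\Xcal$. In \ref{subsection generation} we show that the objects so obtained generate.

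\subsection{Continuous sections}\label{subsection continuous}

\begin{notation}
Let $D$ be the ordered set of dyadic rationals in $[0,1)$. Let $J = D \times \{0,1\}$ with the lexicographic order, so that
\[
(r,0) < (r,1) < (s,0) \quad \text{whenever } r < s.
\]
We put $J_0 = D \times \{0\}$ and $J_1 = D \times \{1\}$. We write $J^\rhd$ for $J$ with a largest element $\infty$ adjoined.
\end{notation}

\begin{construction}\label{construction continuous}
Let $G: J^\op \rightarrow \Rex$ be a functor. For $j \leq j'$ and $c$ in $G(j')$, we write $c|_j$ for the image of $c$ in $G(j)$. A section of $G$ thus comes with maps $c_{j'}|_j \rightarrow c_j$.

For $i = 0,1$ let $u_i: J_i^\op \rightarrow J^\op$ be the inclusion. Consider the endofunctor $p_i = (u_i)_! u_i^*$ of $\Sect(G)$, with its counit $p_i \rightarrow \mathrm{id}$. As $u_i$ is fully faithful, the counit is an isomorphism on the image of $p_i$. Formula \eqref{eq kan} gives
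\begin{align*}
(p_0 c)_{(r,0)} &= c_{(r,0)}, & (p_0 c)_{(r,1)} &= \colim_{s > r} \ c_{(s,0)}|_{(r,1)}, \\
(p_1 c)_{(r,0)} &= c_{(r,1)}|_{(r,0)}, & (p_1 c)_{(r,1)} &= c_{(r,1)}.
\end{align*}
The colimit is taken as $s$ decreases to $r$. We say that $c$ is continuous if both $p_0 c \rightarrow c$ and $p_1 c \rightarrow c$ are isomorphisms. We let $\Cont(G)$ be the full subcategory of $\Sect(G)$ on the continuous sections. By notation \ref{notation sections}, all these constructions are natural in $G$.
\end{construction}

\begin{lemma}\label{lemma retract}
For $i = 0$ and for $i = 1$, the category $\Cont(G)$ is a retract of $\Sect(G u_i)$, naturally in $G$.
\end{lemma}
\begin{proof}
Put $\sigma = p_1 p_0$. The transition functors of $G$ preserve countable colimits, so for $j = (r,0)$ as well as for $j = (r,1)$ we have
\[
(\sigma c)_j = \colim_{s > r} \ c_{(s,0)}|_j.
\]
We claim that $\sigma c$ is continuous. It lies in the image of $p_1$, so we only need to check $p_0 \sigma c \rightarrow \sigma c$ at the elements $j = (r,1)$. There it is the canonical map
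\[
\colim_{s > r} \ \colim_{s' > s} \ c_{(s',0)}|_j \longrightarrow \colim_{s' > r} \ c_{(s',0)}|_j.
\]
Since $D$ is densely ordered, the set $\{s' > r\}$ is the filtered union of the sets $\{s' > s\}$ for $s > r$. So the map is an isomorphism.

If $c$ is continuous then the counits give an isomorphism $\sigma c \simeq c$. Hence $\sigma$ is a retraction of $\Sect(G)$ onto $\Cont(G)$. By definition $\sigma = (u_1)_! u_1^* (u_0)_! u_0^*$ factors through both $\Sect(Gu_0)$ and $\Sect(Gu_1)$.
\end{proof}

\begin{proposition}\label{prop common retract}
Let $\Ycal$ be a $\Rex$-module and let $F: J^\rhd \rightarrow \Ycal$ be a diagram. There is an object $z$ of $\Ycal$ with the following properties:
\begin{enumerate}[\normalfont (i)]
\item The object $z$ is a retract of $\laxcolim F|_{J_0}$, and also a retract of $\laxcolim F|_{J_1}$.
\item For each $j$ in $J$, the map $F(j) \rightarrow F(\infty)$ factors through $z$.
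\end{enumerate}
\end{proposition}
\begin{proof}
For $t$ in $\Ycal$ let $G_t: J^\op \rightarrow \Rex$ be the functor $j \mapsto \shom_\Ycal(F(j),t)$. By lemma \ref{lemma retract} and \eqref{eq lax}, the functor
\[
\Ycal \rightarrow \Spc, \qquad t \mapsto \Cont(G_t)^{\leq 0}
\]
is a retract of the functor corepresented by $\laxcolim F|_{J_i}$, for $i = 0$ and for $i = 1$. Since $\Ycal$ is idempotent complete, it is corepresented by an object $z$ satisfying (i).

A map $F(\infty) \rightarrow t$ restricts to a cocartesian section of $G_t$. Such a section is continuous: the colimits in construction \ref{construction continuous} are then colimits of isomorphisms over a linear order, which is nonempty because $D$ has no largest element. Composing with evaluation at $j$, we obtain natural maps
\[
\Hom_\Ycal(F(\infty),t) \longrightarrow \Cont(G_t)^{\leq 0} \longrightarrow \Hom_\Ycal(F(j),t).
\]
Their composite is restriction along $F(j) \rightarrow F(\infty)$. Item (ii) follows from the Yoneda lemma.
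\end{proof}

\subsection{Interpolation}\label{subsection interpolation}

\begin{notation}\label{notation setting}
For the rest of this section we fix $\Xcal \rightarrow \Ycal$ as in theorem \ref{thm telescope}, and regard $\Xcal$ as a full subcategory of $\Ycal$. It is closed under colimits and under the action of $\Rex$. We let $e: \Ycal \rightarrow \Ycal$ be the right adjoint followed by the inclusion. It takes values in $\Xcal$, and its counit $e(y) \rightarrow y$ is an isomorphism precisely when $y$ belongs to $\Xcal$. By hypothesis $e$ preserves colimits, so it is a morphism of $\Rex$-modules by lemma \ref{lemma linear}. The words ``atomic'' and ``$\kappa$-compact'' will always refer to $\Ycal$.
\end{notation}

\begin{lemma}\label{lemma factor}
Let $f: w \rightarrow x$ be a map with $w$ a $\kappa$-compact object and $x$ in $\Xcal$. Then $f$ factors as
\[
w \longrightarrow e(w') \longrightarrow w' \longrightarrow x
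\]
where $w'$ is $\kappa$-compact and the middle map is the counit. If $w$ is atomic, then $w'$ can be chosen atomic.
\end{lemma}
\begin{proof}
Write $x = \colim_a w_a$ as a $\kappa$-filtered colimit of $\kappa$-compact objects of $\Ycal$. Then $x \simeq e(x) \simeq \colim_a e(w_a)$, so $f$ lifts to some $e(w_a)$. By naturality of the counit, the map $e(w_a) \rightarrow x$ factors through $w_a$. This proves the first assertion.

Suppose that $w$ is atomic. By proposition \ref{prop presentation} there is a localization $b \rightarrow w_a$ with $b$ atomic. Then $e(b) \rightarrow e(w_a)$ is a localization by remark \ref{remark localization}. By lemma \ref{lemma lifting} the map $w \rightarrow e(w_a)$ lifts to $e(b)$, and we may take $w' = b$.
\end{proof}

\begin{proposition}\label{prop interpolation}
Every map $f: b \rightarrow x$ from an atomic object to an object of $\Xcal$ factors through an atomic object which belongs to $\Xcal$.
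\end{proposition}
\begin{proof}
We construct a diagram $F: J^\rhd \rightarrow \Ycal$ which sends $J_0 \cup \{\infty\}$ into $\Xcal$, sends $J_1$ to atomic objects, and sends the arrow $(0,1) \rightarrow \infty$ to $f$.

For $m \geq 0$ let $J^{(m)}$ be the finite subset of $J^\rhd$ consisting of $\infty$ and the pairs $(r,i)$ such that $2^m r$ is an integer. On $J^{(0)}$ we let $F$ be the diagram $e(b) \rightarrow b \rightarrow x$. Suppose that $F$ has been defined on $J^{(m)}$. The set $J^{(m+1)}$ is obtained by inserting two elements
\[
(r + 2^{-m-1}, 0) < (r + 2^{-m-1}, 1)
\]
between each $(r,1)$ and its successor $j$ in $J^{(m)}$. A diagram on a finite linear order is the same as a chain of composable maps. So to extend $F$ we only need to factor each of the maps $F(r,1) \rightarrow F(j)$, first through an object of $\Xcal$ and then through an atomic object. Since $F(r,1)$ is atomic and $F(j)$ belongs to $\Xcal$, this is possible by lemma \ref{lemma factor}. Passing to the union of the $J^{(m)}$ we obtain $F$.

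Let $z$ be the object given by proposition \ref{prop common retract}, so that $f$ factors through $z$. As a retract of $\laxcolim F|_{J_0}$, it belongs to $\Xcal$. As a retract of $\laxcolim F|_{J_1}$, it is atomic, by corollary \ref{cor lax atomic}.
\end{proof}

\subsection{Generation}\label{subsection generation}
We keep notation \ref{notation setting}.

\begin{lemma}\label{lemma compact}
The category $\Xcal$ is generated under colimits by objects which are $\kappa$-compact in $\Ycal$.
\end{lemma}
\begin{proof}
Let $x$ be in $\Xcal$ and let $w_0 \rightarrow x$ be a map with $w_0$ a $\kappa$-compact object. Repeated use of lemma \ref{lemma factor} gives a sequence
\[
w_0 \rightarrow e(w_1) \rightarrow w_1 \rightarrow e(w_2) \rightarrow w_2 \rightarrow \cdots
\]
over $x$, with each $w_m$ a $\kappa$-compact object. Its colimit is $\kappa$-compact and belongs to $\Xcal$. Thus every object of the $\kappa$-filtered category $(\Ycal^\kappa)_{/x}$ maps to an object of the full subcategory $(\Xcal \cap \Ycal^\kappa)_{/x}$. This subcategory is therefore cofinal, and $x$ is the colimit over it.
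\end{proof}

\begin{proof}[Proof of theorem \ref{thm telescope}]
Let $\Xcal'$ be the closure under colimits of the class of atomic objects that belong to $\Xcal$. This class is stable under $[1] \cdot -$ by corollary \ref{cor lax atomic}. By lemma \ref{lemma compact}, it suffices to show that $\Xcal'$ contains every object $x$ of $\Xcal$ which is $\kappa$-compact.

By proposition \ref{prop presentation} we can write $x = b[\Sigma^{-1}]$, where $b$ is atomic and $\Sigma$ is a family of $2$-morphisms with domains $y_j$. By proposition \ref{prop interpolation} the map $b \rightarrow x$ factors as $b \rightarrow z \rightarrow x$, with $z$ an atomic object in $\Xcal$. Let $\Sigma_z$ be the image of $\Sigma$ under $b \rightarrow z$. The map $z \rightarrow x$ inverts $\Sigma_z$, so we obtain maps
\[
x = b[\Sigma^{-1}] \longrightarrow z[\Sigma_z^{-1}] \longrightarrow x.
\]
The composite restricts on $b$ to the localization map, so it is the identity by remark \ref{remark localization}. Applying $e$, and using that $e(x) \simeq x$ and $e(z) \simeq z$, we find that $x$ is a retract of
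\[
e\big(z[\Sigma_z^{-1}]\big) \simeq z[e(\Sigma_z)^{-1}].
\]

The domains of the family $e(\Sigma_z)$ are the objects $e(y_j)$, which belong to $\Xcal$. Let $T$ be the family obtained by restricting each member of $e(\Sigma_z)$ along all maps $z' \rightarrow e(y_j)$ with $z'$ an atomic object in $\Xcal$. This is a small family, up to isomorphism. By proposition \ref{prop interpolation}, every map from an atomic object to $e(y_j)$ factors through some such $z'$. By lemma \ref{lemma detect}, a map out of $z$ therefore inverts $e(\Sigma_z)$ if and only if it inverts $T$. Hence
\[
z[e(\Sigma_z)^{-1}] \simeq z[T^{-1}].
\]
The right hand side is a colimit of $z$ and of objects of the form $z'$ and $[1] \cdot z'$, so it belongs to $\Xcal'$. Since $\Xcal'$ is closed under retracts, it contains $x$.
\end{proof}

\section{Dualizable presentable $n$-categories}

We now return to presentable $n$-categories. For $n \geq 2$ these are modules over a base of the form $\Ecal'\modd_\pr$. Over such a base, atomicity in the linear sense can be tested on the underlying $2$-category. This is why a theorem about $2$-categories suffices for all $n$.

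In \ref{subsection recognition} we isolate the property of the base which is used, and prove theorem \ref{thm main}. In \ref{subsection consequences} we derive the corollaries stated in the introduction, and discuss idempotent ideals and the possibility of iterating the theorem.

\subsection{The recognition theorem}\label{subsection recognition}

\begin{definition}
A rigid base is a commutative algebra $\Vcal$ in $\Rex$-modules whose unit is atomic, and which is generated under colimits by dualizable objects.
\end{definition}

The dualizable objects of a rigid base are atomic, and hence $\kappa$-compact. So $\Vcal$ is a commutative algebra in $\PrL_\kappa$, and $\Vcal^\kappa$ is a commutative algebra in $\Rex$.

\begin{example}\label{example base}
Let $\Ecal$ be a commutative algebra in $\Rex$. Then $\Ecal\modd$ is a rigid base. Indeed, the Hom functor out of its unit is the forgetful functor to $\Rex$, which preserves colimits, and $\Ecal\modd$ is generated under colimits by the dualizable object $\Ecal \otimes \Fr([1])$.
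\end{example}

\begin{notation}
Let $\Vcal$ be a presentable symmetric monoidal category and $\Ycal$ a $\Vcal$-module in $\PrL$. We write $\shom^\Vcal_\Ycal(y,-): \Ycal \rightarrow \Vcal$ for the right adjoint of $- \otimes y$. We say that $y$ is $\Vcal$-atomic if this functor preserves colimits and is $\Vcal$-linear.
\end{notation}

\begin{lemma}\label{lemma base}
Let $\Vcal$ be a rigid base and $\Ycal$ a $\Vcal$-module in $\PrL$. An object $y$ of $\Ycal$ is $\Vcal$-atomic if and only if it is atomic. In this case $d \otimes y$ is atomic for every dualizable object $d$ of $\Vcal$.
\end{lemma}
\begin{proof}
For $d$ dualizable we have natural equivalences
\[
\shom_\Vcal\big(d, \shom^\Vcal_\Ycal(y,t)\big) \simeq \shom_\Ycal(d \otimes y, t) \simeq \shom_\Ycal(y, d^\vee \otimes t).
\]
The functors $\shom_\Vcal(d,-)$ preserve colimits and are jointly conservative. So if $y$ is atomic then $\shom^\Vcal_\Ycal(y,-)$ preserves colimits, and it is $\Vcal$-linear by lemma \ref{lemma linear}. The converse follows by taking $d$ to be the unit. The last assertion follows from the second equivalence.
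\end{proof}

We need the following part of \cite{Ramzi} theorem 1.49.

\begin{theorem}[Ramzi]\label{thm ramzi}
Let $\Vcal$ be a presentable symmetric monoidal category, and let $\Xcal$ be a dualizable object of the category of $\Vcal$-modules in $\PrL$. Then there is a fully faithful morphism of $\Vcal$-modules $\Xcal \rightarrow \Ycal$ whose right adjoint preserves colimits, such that $\Ycal$ is generated by $\Vcal$-atomic objects under colimits and the action of $\Vcal$.
\end{theorem}

\begin{corollary}\label{cor generated}
Let $\Vcal$ be a rigid base. Every dualizable $\Vcal$-module $\Xcal$ in $\PrL$ is generated under colimits by atomic objects.
\end{corollary}
\begin{proof}
Choose $\Xcal \rightarrow \Ycal$ as in theorem \ref{thm ramzi}. The category $\Ycal$ is generated under colimits by the objects $d \otimes y$ with $d$ dualizable and $y$ a $\Vcal$-atomic object. These are atomic by lemma \ref{lemma base}. By theorem \ref{thm telescope}, the category $\Xcal$ is generated under colimits by objects which are atomic in $\Ycal$. Such objects are also atomic in $\Xcal$, since the inclusion preserves colimits and Hom objects.
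\end{proof}

\begin{theorem}\label{thm recognition}
Let $\Vcal$ be a rigid base, and let $\Ccal$ be a dualizable object of $\Vcal^\kappa\modd$. Then there is an algebra $\Acal$ in $\Vcal^\kappa$ and an equivalence of $\Vcal^\kappa$-modules $\Ccal \simeq \RMod_\Acal(\Vcal^\kappa)$.
\end{theorem}
\begin{proof}
Put $\Xcal = \Ind_\kappa(\Ccal)$, so that $\Ccal = \Xcal^\kappa$. By remark \ref{remark rex} (i), $\Xcal$ is a dualizable $\Vcal$-module in $\PrL$, and the evaluation $\ev: \Xcal^\vee \otimes_\Vcal \Xcal \rightarrow \Vcal$ preserves $\kappa$-compact objects. By corollary \ref{cor generated} and remark \ref{remark atomic}, the category $\Ccal$ is the closure under $\kappa$-small colimits of the atomic objects of $\Xcal$.

We first find a single generator. For a $\kappa$-small set $S$ of atomic objects, let $\Ccal_S$ be the closure of $S$ under $\kappa$-small colimits and the action of $\Vcal^\kappa$. These submodules form a $\kappa$-filtered system with union $\Ccal$. Hence $\Ccal = \colim_S \Ccal_S$ in $\Vcal^\kappa\modd$. The unit of $\Vcal^\kappa\modd$ is $\kappa$-compact, so the dualizable object $\Ccal$ is $\kappa$-compact as well. Its identity therefore factors through some $\Ccal_S$, which means that $\Ccal = \Ccal_S$.

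Let $g$ be the coproduct of the objects of $S$. It is atomic by corollary \ref{cor lax atomic}, and hence $\Vcal$-atomic. Each $s$ in $S$ is a retract of $g$, because all Hom categories of $\Xcal$ are nonempty. It follows that $\shom^\Vcal_\Xcal(g,-)$ is conservative. We have seen that it preserves colimits and is $\Vcal$-linear. By \cite{HA} proposition 4.8.5.8 there is an equivalence of $\Vcal$-modules
\[
\Xcal \simeq \RMod_\Acal(\Vcal), \qquad \Acal = \shom^\Vcal_\Xcal(g,g).
\]

We next show that the object underlying $\Acal$ is $\kappa$-compact. Let $f = - \otimes g: \Vcal \rightarrow \Xcal$. Then $f \dashv f^R$ is an adjunction of $\Vcal$-modules. Passing to duals gives an adjunction $(f^R)^\vee \dashv f^\vee$ of $\Vcal$-modules. So the functor $(f^R)^\vee: \Vcal \rightarrow \Xcal^\vee$ has a colimit preserving right adjoint, and it sends the unit to a $\kappa$-compact object $\gamma$. By construction $f^R \simeq \ev(\gamma \otimes -)$. Hence $\Acal = f^R(g) \simeq \ev(\gamma \otimes g)$ is $\kappa$-compact.

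Finally, a right $\Acal$-module is $\kappa$-compact if and only if its underlying object is. Indeed, the $\kappa$-compact modules are the closure under $\kappa$-small colimits of the modules $v \otimes \Acal$ with $v$ in $\Vcal^\kappa$, and these have $\kappa$-compact underlying objects. In the other direction one uses the bar resolution, which is a countable colimit. Restricting our equivalence to $\kappa$-compact objects now gives $\Ccal \simeq \RMod_\Acal(\Vcal^\kappa)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm main}]
Let $\Ecal' = \Ecal\modd^{n-2}_\pr$ and $\Vcal = \Ecal'\modd$. Then $\Vcal$ is a rigid base by example \ref{example base}, and we have
\[
\Vcal^\kappa = \Ecal\modd^{n-1}_\pr, \qquad \Vcal^\kappa\modd_\pr = \Ecal\modd^n_\pr.
\]
So (i) implies (ii) by theorem \ref{thm recognition}. It is clear that (ii) implies (iii). The module $\RMod_\Acal(\Vcal^\kappa)$ is dualizable, with dual $\LMod_\Acal(\Vcal^\kappa)$, by \cite{HA} remark 4.8.4.8. Since $\Ecal\modd^n_\pr$ is idempotent complete, retracts of its dualizable objects are dualizable. Hence (iii) implies (i).
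\end{proof}

\subsection{Consequences and examples}\label{subsection consequences}
We keep the notation $\Vcal^\kappa = \Ecal\modd^{n-1}_\pr$, with $n \geq 2$.

\begin{proof}[Proof of corollaries \ref{cor morita}, \ref{cor brauer} and \ref{cor descent}]
The assignment $\Acal \mapsto \RMod_\Acal(\Vcal^\kappa)$ is symmetric monoidal, and linear functors $\RMod_\Acal(\Vcal^\kappa) \rightarrow \RMod_\Bcal(\Vcal^\kappa)$ correspond to $\Acal$-$\Bcal$-bimodules (\cite{HA} theorems 4.8.5.16 and 4.8.4.1). Thus the objects in item (ii) of theorem \ref{thm main} span the Morita category. Corollary \ref{cor morita} follows from that theorem, since symmetric monoidal functors preserve dualizable objects and every object of a bordism category is dualizable.

The homomorphism in corollary \ref{cor brauer} is injective by the definition of Morita equivalence. If $\Ccal$ is invertible, then $\Ccal$ and its inverse are dualizable, so they are the module categories of algebras $\Acal$ and $\Bcal$. The algebra $\Acal \otimes \Bcal$ is Morita equivalent to the unit, so $\Acal$ is Azumaya. This proves surjectivity.

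Corollary \ref{cor descent} holds because an object in a limit of symmetric monoidal categories is dualizable if and only if all its components are (\cite{HA} proposition 4.6.1.11).
\end{proof}

The standard way to make a dualizable $1$-category without compact objects is to take almost modules with respect to an idempotent ideal. For $n \geq 2$ this construction does not lead out of the class of module categories.

\begin{corollary}\label{cor ideals}
Let $\Acal$ be an algebra in $\Vcal^\kappa$, and let $\Mcal \rightarrow \Acal$ be a map of $\Acal$-bimodules in $\Vcal^\kappa$ such that both induced maps $\Mcal \otimes_\Acal \Mcal \rightarrow \Mcal$ are equivalences. Let $\Ccal$ be the full subcategory of $\RMod_\Acal(\Vcal^\kappa)$ on the modules $\Ncal$ for which $\Ncal \otimes_\Acal \Mcal \rightarrow \Ncal$ is an equivalence. Then $\Ccal \simeq \RMod_\Bcal(\Vcal^\kappa)$ for some algebra $\Bcal$ in $\Vcal^\kappa$.
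\end{corollary}
\begin{proof}
The functor $- \otimes_\Acal \Mcal$ is a colocalization with image $\Ccal$ (\cite{HTT} proposition 5.2.7.4). It is $\Vcal^\kappa$-linear and preserves $\kappa$-small colimits, so it exhibits $\Ccal$ as a retract of $\RMod_\Acal(\Vcal^\kappa)$. Now apply theorem \ref{thm main}.
\end{proof}

\begin{example}
Here is a case where an atomic object can be seen directly. We work with presentable stable categories, so that $\Ecal = \Sp$ and $n = 2$ in the setting of \cite{Stefanich}. Let $\Acal$ be the category of spectra graded by the additive monoid $\RR_{\geq 0}$, and let $\Mcal$ be the ideal of objects concentrated in positive degrees. Then $\Mcal$ is the colimit of the ideals of objects in degrees $\geq 1/m$. Each of these is a free $\Acal$-module of rank one, and the transition functors are shifts. It follows that $\Mcal \otimes_\Acal \Mcal \simeq \Mcal$.

Let $\Zcal$ be the category of functors $F$ from the poset $\RR_{\geq 0}$ to spectra such that $\colim_{s < r} F(s) \simeq F(r)$ for all $r$. The category $\Acal$ acts on $\Zcal$ by shifts. The category of all functors on this poset consists of the modules over an algebra in $\Acal$, and $\Zcal$ is a retract of it. So $\Zcal$ is a dualizable $\Acal$-module, that is, an atomic object. On the other hand $\Zcal \otimes_\Acal \Mcal$ is the colimit of the subcategories of $\Zcal$ on the functors vanishing on $[0,1/m]$, which is $\Zcal$ itself. Thus $\Zcal$ is a nonzero atomic object of the subcategory $\Ccal$ of corollary \ref{cor ideals}. It is a category of the kind which has no compact generators at level $1$, and at level $2$ it provides the missing atomic object.
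\end{example}

\begin{remark}
Let $\Ccal$, $g$, $\gamma$ and $\Acal$ be as in the proof of theorem \ref{thm recognition}. Suppose in addition that the evaluation of $\Ccal$ has a right adjoint in the $2$-category of $\Vcal^\kappa$-modules, as happens when $\Ccal$ is invertible or fully dualizable. Then $\ev$ preserves $\Vcal$-atomic objects. The object $\gamma \otimes g$ is $\Vcal$-atomic, so $\Acal \simeq \ev(\gamma \otimes g)$ is $\Vcal$-atomic in $\Vcal$, which is to say dualizable. If $n \geq 3$, theorem \ref{thm main} applies a second time, and shows that $\Acal$ is itself a category of modules.
\end{remark}

\begin{warning}
In the preceding remark we do not claim that the unit of $\Acal$ is an atomic generator, so we do not obtain an $\mathbb{E}_2$-algebra. It is natural to ask whether, for $k < n$, every $k$-dualizable presentable $n$-category is the $k$-fold category of modules over an $\mathbb{E}_k$-algebra in $\Ecal\modd^{n-k}_\pr$. Theorem \ref{thm main} answers this for $k = 1$, which for $n = 2$ is the whole question. We do not know the answer for $2 \leq k < n$.
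\end{warning}

\end{document}
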